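\documentclass[letterpaper,12pt]{article}
\usepackage[letterpaper, total={6.5in, 9in}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\LK}{\mathit{LK}}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks

\title{Hamiltonicity of Unilateral Preference Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Cooper--Frieze graph $\CF(n,k)$, or random $k$-nearest neighbor graph, arises when the edges of $K_n$ receive independent uniform weights and every vertex keeps its $k$ lightest edges. Frieze asked for the least $k$ that makes this graph Hamiltonian, and Frieze, Krivelevich and Michaeli showed that a large constant suffices. We prove that the answer is $3$. With high probability $\CF(n,3)$ has a Hamilton cycle, although its average degree is below $4$, while every matching of $\CF(n,2)$ misses a positive fraction of the vertices.
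\end{abstract}

\section{Introduction}

Give the edges of the complete graph $K_n$ independent, uniformly distributed weights, and say that a vertex \emph{prefers} the $k$ lightest edges incident to it. Two random graphs result. The edges preferred by both ends form the bilateral preference graph $\LK(n,k)$ of La and Kabkab~\cite{LK}, which Dabirian and Subramanian~\cite{DS} showed to become connected at $k\sim\log n$. The edges preferred by at least one end form the unilateral preference graph $\CF(n,k)$ of Cooper and Frieze~\cite{CF}, which is connected with high probability already for $k=3$.

In this paper we find how many unilateral preferences are needed for a Hamilton cycle. This is the complete graph case of a problem of Frieze~\cite[Problem 48]{FBib}, who predicted that the answer is $3$ or $4$. The best earlier result, due to Frieze, Krivelevich and Michaeli~\cite{FKM}, is that a sufficiently large constant $k$ is enough. Our main result, proved as Theorem~\ref{thm:ham}, is the following.

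\begin{thm}\label{thm:main1}
For every $k\ge3$, the random graph $\CF(n,k)$ is Hamiltonian with high probability.
\end{thm}

\paragraph{Outline of the Proof of the Main Result:}
The usual rotation--extension argument needs P\'osa rotations to branch. At a vertex of degree three there is only one way to continue rotating, and nearly half of the vertices of $\CF(n,3)$ have degree three. We therefore use rotations only when very little is left to do. After setting aside a small reserve of random edges, we proceed in three steps.

First, we show that the remaining graph has a subgraph of maximum degree two with $n-o(n)$ edges (Theorem~\ref{thm:large}). An obstruction would give a nontrivial solution of a system of integral equations on the limiting tree, and we rule out such solutions without solving the system. Second, we use half of the reserve to extend any small, well scattered matching to a $2$-factor. If the matching is random and the $2$-factor is a uniformly chosen extension of it, then a switching argument shows that there are at most $\log^{10}n$ cycles (Theorem~\ref{thm:few}). The point is that switching two edges of the matching does not change the number of extensions. Third, we join these cycles by rotations, with the other half of the reserve supplying the branching.

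\medskip
The value $3$ cannot be lowered, even if we ask only for an almost perfect matching. The next statement is proved as Theorem~\ref{thm:two}.

\begin{thm}\label{thm:main2}
There is a constant $c_*>0$ such that, for $k\le2$, with high probability every matching of $\CF(n,k)$ misses at least $c_*n$ vertices.
\end{thm}

\noindent\textbf{Remark:} Together with~\cite{CF}, these theorems show that $k=3$ is the least value giving connectivity, a perfect matching (for even $n$), or a Hamilton cycle with high probability. The average degrees of $\CF(n,k)$ and $\LK(n,k)$ add up to $2k$, so by~\cite[Theorem 1.2]{DS} the mean degree of $\CF(n,3)$ tends to $63/16$; see also~\cite{FKM}. Theorem~\ref{thm:main1} can also be read dynamically. Offer the edges of $K_n$ in random order, and accept an edge whenever one of its ends has degree less than three. The accepted edges, about $63n/32$ in number, contain a Hamilton cycle with high probability.

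\smallskip
\noindent\textbf{Open Problems:} We do not determine the matching number of $\CF(n,2)$, or the largest number of edge-disjoint Hamilton cycles in $\CF(n,k)$. Our proof samples a uniform $2$-factor, and it would be interesting to find the cycle in nearly linear time.

\smallskip
\noindent\textbf{Organization of Paper:} Section~\ref{sec:related} reviews earlier work. Section~\ref{sec:model} defines the reserve, and Section~\ref{sec:structure} collects typical properties of the graph and its local limit. Section~\ref{sec:two} treats $k\le2$. The three steps above occupy Sections~\ref{sec:large}, \ref{sec:few} and~\ref{sec:ham}.

\subsection{Related Work}\label{sec:related}

Cooper and Frieze~\cite{CF} proved that $\CF(n,k)$ is connected with high probability for $k\ge3$, and that for $k=2$ the probability of connectivity stays away from $0$ and $1$. Pittel and Weishaar~\cite{PW} studied the bipartite analogue, which has a perfect matching for $k=3$ but not for $k=2$. In~\cite{FKM}, Hamiltonicity for large $k$ is derived from expansion and is used to build Hamilton cycles online. For the bilateral model, besides~\cite{LK,DS}, we mention the study of its local limit by Moharrami et al.~\cite{MSLS}.

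If the vertices choose their $k$ edges independently of each other, one obtains the $k$-out graph. Bohman and Frieze~\cite{BF} proved that $3$-out is Hamiltonian, and Frieze~\cite{F2out} proved that $2$-out has a perfect matching. These graphs have average degree about $2k$. Shared weights make $\CF(n,k)$ much sparser, and Theorem~\ref{thm:main2} shows that the second result does not carry over. Among other models of minimum degree three, random cubic graphs are Hamiltonian~\cite{RW}. So are uniform random graphs with minimum degree three and average degree above roughly $5.3$, by Anastos and Frieze~\cite{AF}. That constant comes from the analysis of P\'osa sets by Frieze and Pittel~\cite{FP}.

Several of our tools are borrowed. The plan of first finding a large $2$-matching and then applying rotations~\cite{Posa} is that of~\cite{BF,AF}. The message recursion in Section~\ref{sec:large} and the resulting bound come from the cavity method of Bordenave, Lelarge and Salez~\cite{BLS}, Salez~\cite{Salez} and Lelarge~\cite{Lel}; we include a proof of the part we need. Reusing random edges through a union bound over the few already used is familiar from booster arguments~\cite{Kri}. The walk in Lemma~\ref{lem:walk} is that of Thomason's lollipop argument~\cite{Tho}. The comparison of extension counts in Theorem~\ref{thm:few} is similar in spirit to the planting proof of the spread lemma~\cite{MNSZ}.

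\section{Mathematical Model}\label{sec:model}

We take the weights $\xi(e)$ to be uniform on $[0,n]$ and assume that they are distinct. The graphs $\CF(n,k)$ increase with $k$. Except in Section~\ref{sec:two}, we take $k=3$ and write $G=\CF(n,3)$. The \emph{third edge} of a vertex $v$ is its third lightest edge, and $T_v$ is the weight of that edge. Let $G^L$ be the graph of all edges of $K_n$ of weight at most $L$. For a graph $R$ we write $v(R)$ and $e(R)$ for its numbers of vertices and edges. A \emph{$2$-matching} is a spanning subgraph of maximum degree at most two, and a \emph{$2$-factor} is a $2$-matching with $n$ edges. We abbreviate ``with high probability'' to w.h.p.

The reserve depends on a large integer $K$, fixed in Lemma~\ref{lem:typical}, and a small $\varepsilon>0$, fixed afterwards in Theorem~\ref{thm:large}. Put
\[A=\{v:T_v\le K\}.\]
Give the vertices independent labels $0,1,2$ with probabilities $1-2\varepsilon,\varepsilon,\varepsilon$. For $i=1,2$, let $W_i$ be the set of vertices $w\notin A$ with label $i$ such that $\deg_G(w)\ge4$ and the third edge of $w$ leads to a vertex of $A$. This vertex is the \emph{head} $h(w)$. Let $W=W_1\cup W_2$, and define
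\[H=G-\{wh(w):w\in W\},\qquad H_Z=H+\{wh(w):w\in Z\}\quad(Z\subseteq W),\qquad G_1=H_{W_1}.\]

\begin{lem}\label{lem:heads}
The graph $H$ has minimum degree at least three. Given $(H,A,W_1,W_2)$, the heads are independent, and $h(w)$ is uniform on $A\setminus N_H(w)$.
\end{lem}
\begin{proof}
The removed edges have weight above $K$, so a vertex of $A$ keeps its three preferred edges. A vertex outside $A$ loses an edge only if it lies in $W$, and then it loses one out of at least four.

For $w\in W$, the weights $\xi(wa)$ with $a\in A\setminus N_H(w)$ all exceed $K$, and the least of them is $\xi(wh(w))$. Permuting these weights does not affect the preferences of any vertex of $A$, so the only change in $G$ is that the head of $w$ moves. Such permutations preserve the law of the weights and the tuple $(H,A,W_1,W_2)$, and for different $w$ they involve disjoint sets of edges.
\end{proof}

\section{Asymptotic Structure of $\CF(n,k)$ Graphs}\label{sec:structure}

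We start with a bound that lets us count subgraphs as in a sparse binomial random graph.

\begin{lem}\label{lem:subgraph}
There are a constant $C_0\ge2$ and a function $\theta$ with $\theta(L)\to0$ as $L\to\infty$ such that the following holds for large $n$. If $R\subseteq K_n$ has maximum degree at most $n/2$ and $S\subseteq[n]$, then
\[\PP(R\subseteq G,\ T_v>L\text{ for all }v\in S)\le(C_0/n)^{e(R)}\theta(L)^{|S|}.\]
\end{lem}
\begin{proof}
Assign each edge of $R$ to an end that is to prefer it. There are at most $2^{e(R)}$ assignments, and each vertex $v$ receives $d_v\le3$ edges. Let $T'_v\ge T_v$ be the third smallest weight at $v$ outside $R$. Conditioning on the weights outside $R$ bounds the probability for a given assignment by
\[n^{-e(R)}\,\EE\prod_vg_v,\qquad g_v=(T'_v)^{d_v}\one(v\notin S\text{ or }T'_v>L).\]
Each weight affects at most two of the $g_v$. In this situation Finner's generalized H\"older inequality~\cite{Fin} gives $\EE\prod g_v\le\prod\|g_v\|_2$. The variables $T'_v$ have uniformly exponential tails, and the result follows.
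\end{proof}

\begin{lem}\label{lem:typical}
There are positive constants $\delta,C_1,c$ with $c\le1/(12C_1)$, and a positive integer $K$, such that the following hold w.h.p.\ for $\rho=\lfloor c\log n\rfloor$ and $\Lambda=2\lceil\log n\rceil$.
\begin{enumerate}
\item[(P1)] Every $T_v$ is at most $\Lambda$, and $G^\Lambda$ has maximum degree at most $10\log n$.
\item[(P2)] Every $R\subseteq G$ with $v(R)\le\delta n$ has $e(R)\le1.01\,v(R)$.
\item[(P3)] Every $R\subseteq G$ with $v(R)\le\sqrt n$ has $e(R)-v(R)\le C_1v(R)/\log n$.
\item[(P4)] All but $o(n)$ vertices are \emph{regular}: their ball of radius $\rho$ in $G$ induces a tree, and their ball of radius $4\rho$ has at most $n^{0.1}$ vertices.
\item[(P5)] At most $\delta n/10$ vertices lie outside $A$. Every path of $G$ with $\lfloor\rho/10\rfloor$ edges has at least $\rho/50$ vertices of $A$ in even positions and at least $\rho/50$ in odd positions.
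\end{enumerate}
\end{lem}
\begin{proof}
Binomial tail bounds give (P1), so we need only count subgraphs to which Lemma~\ref{lem:subgraph} applies. For $1\le j\le v$, the expected number of these with $v$ vertices and $v+j$ edges is at most $C^v(v/n)^j$, with $C$ absolute. Summing over $v$ with $j=\lfloor0.01v\rfloor+1$ gives (P2) for small $\delta$. For $v\le\sqrt n$ and $j=\lfloor C_1v/\log n\rfloor+1$, the bound is at most $n^{-1/4}(Ce^{-C_1/4})^v$, which gives (P3) for large $C_1$.

Choose $c\le1/(12C_1)$ with $C_0^{5\rho}\le n^{0.05}$. A ball of radius $4\rho$ has expected size $O(n^{0.05})$. A ball of radius $\rho$ contains a cycle with probability $O(\rho^2C_0^{2\rho+1}/n)$. Markov's inequality gives (P4).

A path violating (P5) has at least $\rho/40$ vertices outside $A$. So (P5) fails with probability at most $2^n\theta(K)^{\delta n/10}+n(2C_0)^\rho\theta(K)^{\rho/40}$, which is $o(1)$ for large $K$.
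\end{proof}

In the \emph{Poisson weighted infinite tree}~\cite{AS}, the weights of the edges from each vertex to its children form an independent Poisson process of rate one on $(0,\infty)$. We order the children by weight, add independent labels, and define preferences, $G$, $A$, $W_i$ and $H$ by the same rules as before. All degrees in $G$ are almost surely finite.

\begin{lem}\label{lem:local}
The weighted and labeled graphs $\CF(n,2)$, $G$ and $H$, together with the sets $A$ and $W_i$, converge locally in probability to their counterparts on this tree.
\end{lem}
\begin{proof}
For fixed $L$, the graph $G^L$ is a binomial random graph with independent uniform weights. It converges locally in probability to the tree with its edges heavier than $L$ removed. Whether a vertex prefers an edge of $G^L$ can be read from $G^L$. By Lemma~\ref{lem:subgraph}, the probability that an edge of $G$ heavier than $L$ comes within distance $r$ of a given vertex is $O_r(\theta(L))$. Now let $L\to\infty$.
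\end{proof}

In particular these limits obey the mass transport principle~\cite{AL}: under any invariant rule for sending nonnegative mass between vertices, the root sends and receives the same expected amount.

A \emph{star} in $W_i$ consists of a \emph{center} and three \emph{leaves} adjacent to it in $H$, such that all four vertices lie in $W_i$ and have degree three in $H$. Note that a center has no $H$-neighbor in $A$.

\begin{lem}\label{lem:stars}
For fixed $K$ and $\varepsilon$, w.h.p.\ each $W_i$ contains $\Omega(n)$ disjoint stars.
\end{lem}
\begin{proof}
A star meets boundedly many others, so it suffices that the root of the tree is a center with positive probability. Let its first two child edges have weight below $1$, its third a weight in $(K,K+1)$, and its fourth a weight in $(K+1,K+2)$. Let the third child lie in $A$, and let no child after the fourth prefer its parent edge. For each of the children number $1$, $2$ and $4$, require that all its child edges are heavier than $K+2$, that its second child lies in $A$, and that its third child, but no later one, prefers its parent edge. Give label $i$ to the root and these three children. This event has positive probability and produces a star.
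\end{proof}

\section{Unmatched Vertices of $\CF(n,k)$ Graphs for $k\le2$}\label{sec:two}

\begin{lem}\label{lem:half}
The limiting proportion $d$ of vertices of degree two in $\CF(n,2)$ exceeds $1/2$.
\end{lem}
\begin{proof}
On the tree, a child at weight $w$ prefers its parent edge with probability $(1+w)e^{-w}$. Given that the second child of the root is at weight $t$, the number of later children that do so is Poisson with mean $V=(2+t)e^{-t}$. Since $t$ has density $te^{-t}$, we get $\EE V=3/4$ and $\EE V^2=22/27$, so $\mathrm{Var}\,V>1/4$. The function $(e^{-x}-1+x)/x^2$ is decreasing and exceeds $1/3$ at $x=5/4$. As $V\le2$, taking $x=V-3/4$ gives
\[d=\EE e^{-V}\ge e^{-3/4}\left(1+\tfrac13\mathrm{Var}\,V\right)>\tfrac{13}{12}e^{-3/4}>0.51.\qedhere\]
\end{proof}

\begin{thm}\label{thm:two}
There is $c_*>0$ such that w.h.p.\ every matching of $\CF(n,2)$, and hence of $\CF(n,1)$, misses at least $c_*n$ vertices.
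\end{thm}
\begin{proof}
Form an auxiliary multigraph on $[n]$ that has, for each vertex of degree two, an edge joining its two neighbors. On the tree, the auxiliary edges at the root come from the children $x$ that prefer their parent edge and have no child after the first that prefers its edge to $x$. Such an auxiliary edge leads to the first child of $x$, and the condition does not involve the subtree of that first child. So the auxiliary multigraph converges locally to a Poisson Galton--Watson tree. Its mean offspring is $2d>1$, by mass transport.

Let $q<1$ be the extinction probability. Let $S$ be the set of vertices of degree two whose auxiliary edge lies in a component with more than $L$ vertices. All neighbors of $S$ in $\CF(n,2)$ lie in such components. As $n\to\infty$ and then $L\to\infty$, these components have $(d(1-q^2)+o(1))n$ edges and $(1-q+o(1))n$ vertices. Since
\[2d=\frac{\log(1/q)}{1-q}>\frac2{1+q},\]
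we have $|S|-|N(S)|\ge c_*n$ w.h.p.\ for some fixed $L$ and $c_*>0$. A matching covers at most $|N(S)|$ vertices of $S$.
\end{proof}

\section{Large $2$-Matchings in $\CF(n,3)$}\label{sec:large}

We first study a fixed point equation, and then relate it to $2$-matchings of $H$. Let $T$ be the third point of a Poisson process of rate one, with density $f(t)=t^2e^{-t}/2$, and put
\[\Phi(t)=\PP(T>t)=e^{-t}(1+t+t^2/2),\qquad\lambda(t)=\int_t^\infty\Phi=e^{-t}(3+2t+t^2/2).\]
We need one numerical estimate.

\begin{lem}\label{lem:numeric}
With $\lambda=\lambda(T)$, we have $\EE[e^{-\lambda}(\lambda-0.4)^+]>0.12$ and $\EE[e^{-\lambda}(0.4-\lambda)^+]<0.052$.
\end{lem}
\begin{proof}
Write $f=\eta\Phi=-\eta\lambda'$, where $\eta(t)=t^2/(2+2t+t^2)$ is increasing. As $\eta(6)=0.72$, the second expectation is at most
\[0.72\int_0^{0.4}e^{-u}(0.4-u)\,du+0.4\int_6^\infty(f-0.72\,\Phi)=0.72(e^{-0.4}-0.6)+0.496e^{-6}<0.052.\]
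For the first, note that when $\lambda(t)\ge0.4$,
\[\Theta(t):=\int_t^\infty\Phi e^{-\lambda}(\lambda-0.4)^+=e^{-0.4}-(\lambda(t)+0.6)e^{-\lambda(t)}.\]
The following are lower bounds $\eta_i\le\eta(t_i)$ and $\Theta_i\le\Theta(t_i)$.
\[\begin{array}{c|ccccccccc}
t_i&0.25&0.5&0.75&1&1.25&1.5&1.75&2&2.5\\\hline
\eta_i&.024&.076&.138&.200&.257&.310&.357&.400&.471\\
\Theta_i&.456&.416&.371&.323&.273&.223&.175&.132&.063
\end{array}\]
With $\eta_0=0$, the first expectation is at least $\sum_i(\eta_i-\eta_{i-1})\Theta_i>0.121$.
\end{proof}

A \emph{profile} is a pair $(a,c)$ of measurable functions on $[0,\infty)$ with $0\le a\le\Phi$ and $0\le c\le1-\Phi$. Given a profile, mark each point $w$ of the Poisson process independently with $(\chi,M)\in\{0,1\}^2$, where
\[\PP(\chi=1)=\Phi(w),\qquad\PP(\chi=1,M=1)=a(w),\qquad\PP(\chi=0,M=1)=c(w).\]
The points stand for the children of a vertex, $\chi$ records whether the child prefers its parent edge, and $M$ is a message sent by the child. A point is \emph{kept} if it is among the first three or has $\chi=1$. Let $D\ge3$ be the number of kept points, and let the \emph{count} $Z$ be the sum of their marks $M$. Define $Z^-$ in the same way with ``first two'' in place of ``first three''. Put $Z^w=Z^-$ if $w<T$, and $Z^w=Z$ otherwise. The image of the profile is the profile $\mathcal T(a,c)=(a^*,c^*)$ given by
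\[a^*(w)=\PP(T>w,\,Z^w\le1),\qquad c^*(w)=\PP(T\le w,\,Z^w\le1).\]
If a point is inserted at $w$, the other kept points have total mark $Z^w$. So for $g\ge0$ the Mecke formula for Poisson processes gives
\begin{equation}\label{eq:mecke}
\EE[Zg(Z-1)]=\int_0^\infty\Big(a(w)\,\EE g(Z^w)+c(w)\,\EE[g(Z^w);T>w]\Big)\,dw.
\end{equation}
Replacing $(a,c)$ by $(\Phi,1-\Phi)$ as the coefficients on the right gives the expected sum of $g(Z-M)$ over all kept points.

For integer random variables $X,Y$ we write $x_j=\PP(X=j)$ and $x_{\ge j}=\PP(X\ge j)$, and likewise $y_j$ and $y_{\ge j}$. We set
\[\Delta(X,Y)=2x_0+x_1-2y_{\ge3}.\]

\begin{lem}\label{lem:fixed}
Suppose that $\mathcal T$ maps each of the profiles $(a,c)$ and $(a^*,c^*)$ to the other, and let $X$ and $Y$ be their counts. If $\Delta(X,Y)\ge0$, then one of $a+c$ and $a^*+c^*$ is identically $1$ and the other is identically $0$.
\end{lem}
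\begin{proof}
\emph{Step 1: Two identities.} By~\eqref{eq:mecke} with $g(j)=\one(j\le1)$,
\[x_1+2x_2=\int(aa^*+ac^*+ca^*)=y_1+2y_2=:\sigma.\]
Hence $\Delta(X,Y)=2-\sigma-2x_{\ge3}-2y_{\ge3}$ is symmetric, and we may assume $y_{\ge3}\le x_{\ge3}$. Then
\begin{equation}\label{eq:assume}
2x_0+x_1\ge2y_{\ge3},\qquad2y_0+y_1\ge2y_{\ge3}.
\end{equation}
Summing the same $g$ over all kept points gives
\begin{equation}\label{eq:mean}
\EE[D;X\le1]+2x_2=\int\big(\Phi(a^*+c^*)+(1-\Phi)a^*\big)=\int(a^*+\Phi c^*)=\EE Y,
\end{equation}
and likewise with $X$ and $Y$ exchanged. Put $\nu=\EE[D-3;X\le1]$. Subtracting $\sigma$ from~\eqref{eq:mean},
\begin{equation}\label{eq:balance}
\EE[Y;Y\ge3]=3x_0+2x_1+\nu.
\end{equation}

\emph{Step 2: A comparison with the Poisson law.} The function $p(w)=a(w)+c(w)=\PP(Y^w\le1)$ is nonincreasing. So are $\pi(t)=t^{-1}\int_0^tp$ and $\alpha(t)=\int_t^\infty a$. Given $T=t$, the count $X$ is the independent sum
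\begin{equation}\label{eq:law}
\mathrm{Bin}(2,\pi(t))+\mathrm{Bernoulli}(p(t))+\mathrm{Poisson}(\alpha(t)),
\end{equation}
which is stochastically nonincreasing in $t$. The same holds for $Y$. Since also $Z^w\le Z$, for nondecreasing $g$ the right side of~\eqref{eq:mecke} is at most $\EE g(Z)\int(a+\Phi c)=\EE g(Z)\,\EE Z$. Thus for $Z\in\{X,Y\}$,
\begin{equation}\label{eq:subpoisson}
\EE[Z;Z\ge j+1]\le\EE Z\cdot\PP(Z\ge j),\qquad\PP(Z=1)\ge\EE Z\cdot\PP(Z=0),
\end{equation}
the second inequality being the case $j=1$ of the first.

\emph{Step 3: Bounds on the means.} Let $\mu=\EE Y$ and $L_j=\EE[Y-j\mid Y\ge j]$, with $L_j=0$ if $y_{\ge j}=0$. We have $\EE(Y-j)^+=y_{\ge j}L_j=y_{\ge j+1}(1+L_{j+1})$, so~\eqref{eq:subpoisson} yields
\begin{equation}\label{eq:fraction}
L_j\le\frac{\mu(1+L_{j+1})}{1+j+L_{j+1}}\le\mu.
\end{equation}
Also $2y_0+y_1=2-\mu+y_{\ge3}(1+L_3)$, so~\eqref{eq:assume} gives $\mu\le2+y_{\ge3}(L_3-1)$. If $\mu>2$, then $L_3\le\mu(1+\mu)/(4+\mu)<\mu-1$, which contradicts this. Hence $\mu\le2$, and~\eqref{eq:fraction} gives in turn
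\[L_7\le2,\qquad L_6\le\tfrac23,\qquad L_5\le\tfrac12,\qquad L_4\le\tfrac6{11},\qquad L_3\le\tfrac{17}{25}.\]

We claim that $\EE X\ge7/4$. Put $r=y_{\ge2}$. By~\eqref{eq:mean} for $\EE X$, and since $D\ge3$,
\[\EE X\ge2+y_0+y_1-2y_{\ge3}.\]
If $y_0\le1/4$, the claim follows from~\eqref{eq:assume}. Otherwise~\eqref{eq:subpoisson} gives $1-r\ge(1+\mu)/4$ and $3y_{\ge3}\le\mu r$, so $\EE X-2\ge(2\mu^2-3\mu+3)/12>0$.

\emph{Step 4: An upper bound on $\nu$.} By~\eqref{eq:balance} and~\eqref{eq:assume},
\[2(3x_0+2x_1+\nu)=2(3+L_3)y_{\ge3}\le\tfrac{92}{25}(2x_0+x_1),\quad\text{that is,}\quad4x_1+25\nu\le17x_0.\]
Since $x_1\ge\frac74x_0$ by~\eqref{eq:subpoisson}, we obtain
\begin{equation}\label{eq:nu}
\nu\le0.4\,x_0.
\end{equation}
We also obtain $\kappa:=x_0+x_1\le\frac{21}4x_0$. By~\eqref{eq:balance} and~\eqref{eq:subpoisson} we have $2\kappa+x_0\le2r$, and therefore $\kappa\le\frac{21}{23}r$.

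\emph{Step 5: A lower bound on $\nu$.} The function $p$ decreases from $\PP(Y^-\le1)$ to $\PP(Y\le1)=1-r$. The difference is the probability that $Y^-=1$ and the third point has marks $(0,1)$. Given $T=t$, this is $c^*(t)$ times the probability that an independent sum of the form $\mathrm{Bin}(2,\cdot)+\mathrm{Poisson}(u)$ equals one. The latter is at most $1/2$: it is bounded by $(1+u)e^{-u}/2$ for $u\le1$, and by $ue^{-u}$ for $u\ge1$. By the monotonicity in Step 2, $c^*(t)=\PP(T\le t,X\le1)\le(1-\Phi(t))\kappa$. So the difference is at most $\kappa/4$, and
\[\tfrac{71}{92}\,r\le1-p(w)\le r\qquad\text{for all }w.\]
By~\eqref{eq:law}, $\PP(X=0\mid T=t)=\omega(t)e^{-\alpha(t)}$, where $\omega=(1-\pi)^2(1-p)$ satisfies $0.45r^3\le\omega\le r^3$.

Given $T=t$, we have $D-3=N_0+N_1$, where $N_i$ counts the later kept points with $M=i$. The variable $N_0$ has mean $\lambda(t)-\alpha(t)$ and is independent of $X$, while $\EE[N_1;X\le1\mid T=t]=\alpha(t)\PP(X=0\mid T=t)$. Thus $\nu\ge\EE[\lambda(T);X=0]$. With all functions evaluated at $T$, it follows that
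\[\nu-0.4\,x_0\ge\EE\big[\omega\,e^{\lambda-\alpha}\,e^{-\lambda}(\lambda-0.4)\big].\]
Both $\lambda$ and $\lambda-\alpha$ are nonincreasing. So we can only decrease the right side by replacing $e^{\lambda-\alpha}$ with its value $b>0$ at the point where $\lambda=0.4$. Lemma~\ref{lem:numeric} now gives
\[\nu-0.4\,x_0\ge b\,r^3(0.45\cdot0.12-0.052)=0.002\,b\,r^3.\]
With~\eqref{eq:nu} this forces $r=0$. Then $p\equiv1$, so $X^-\ge2$ and $a^*+c^*\equiv0$.
\end{proof}

We now define messages on the directed edges of $H$, both in the finite graph and on the tree. Let $e_1$ and $e_2$ be the first two elementary symmetric polynomials. Starting from $\varphi^0\equiv0$, put
\[\psi^t_{uv}=\frac{1+e_1}{1+e_1+e_2}\big(\varphi^t_{xu}:x\in N_H(u)\setminus\{v\}\big),\qquad
\varphi^{t+1}_{vu}=\frac{e_1}{e_2}\big(\psi^t_{xv}:x\in N_H(v)\setminus\{u\}\big).\]
These are positive and finite because $H$ has minimum degree three. Both maps are nonincreasing in each variable. Hence $\varphi^t$ increases to a limit $\varphi\in(0,\infty]$ and $\psi^t$ decreases to a limit $\psi$. Let $I=\one(\varphi=\infty)$ and $J=\one(\psi>0)$. Passing to the limit gives
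\begin{equation}\label{eq:IJ}
J_{uv}=\one\Big(\sum_{x\in N_H(u)\setminus\{v\}}I_{xu}\le1\Big),\qquad I_{vu}=\one\Big(\sum_{x\in N_H(v)\setminus\{u\}}J_{xv}\le1\Big),
\end{equation}
where we use $e_1/e_2\ge2/e_1$ if all the arguments tend to zero. Let $X_u=\sum_xI_{xu}$ and $Y_u=\sum_xJ_{xu}$. Put $\Delta_\varepsilon=\Delta(X_o,Y_o)$, where $o$ is the root of the tree.

\begin{lem}\label{lem:cavity}
If $\Delta_\varepsilon\le0$, then w.h.p.\ $H$ has a $2$-matching with $n-o(n)$ edges.
\end{lem}
\begin{proof}
Let $z^t_{vu}=\varphi^t_{vu}\psi^t_{uv}/(1+\varphi^t_{vu}\psi^t_{uv})$, and define $\tilde z^t_{vu}\ge z^t_{vu}$ in the same way with $\varphi^{t+1}$ in place of $\varphi^t$. Substituting the recursions gives
\[\sum_vz^t_{vu}=\frac{e_1+2e_2}{1+e_1+e_2}\big(\varphi^t_{xu}:x\in N_H(u)\big)\le2,\qquad\sum_u\tilde z^t_{vu}=2.\]
So the edge values $(z^t_{uv}+z^t_{vu})/2$ form a fractional $2$-matching: they lie in $[0,1]$ and sum to at most two at each vertex.

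On the tree, let $v$ send the mass $\varphi_{vu}\psi_{uv}/(1+\varphi_{vu}\psi_{uv})$ to $u$ whenever $I_{vu}=0$ and $J_{uv}=1$. A vertex with $Y_v\ge3$ has $I_{vu}=0$ for all $u$, so it sends total mass $2$ by the second identity. Only vertices with $X_u\le1$ receive mass, and for them $\sum_vz^t_{vu}$ tends to $X_u$ plus the mass received. If $X_u\ge2$, this sum tends to $2$ by the first identity. By mass transport,
\[\lim_{t\to\infty}\EE\sum_vz^t_{vo}\ge2x_{\ge2}+x_1+2y_{\ge3}=2-\Delta_\varepsilon\ge2.\]
For fixed $t$ the sum is a bounded local function. So by Lemma~\ref{lem:local}, w.h.p.\ $H$ has a fractional $2$-matching of total value $n-o(n)$.

Take an optimal extreme point of the polytope of fractional $2$-matchings. Its nonintegral edges are no more numerous than the tight vertices they meet, and each such vertex meets at least two of them. So they form disjoint cycles, on which consecutive values sum to one. Rounding loses at most $1/2$ per cycle. By Lemma~\ref{lem:subgraph} the expected number of cycles of any fixed length is bounded, so w.h.p.\ any family of disjoint cycles has size $o(n)$.
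\end{proof}

\begin{thm}\label{thm:large}
If $\varepsilon>0$ is small enough, then w.h.p.\ $H$ has a $2$-matching with $n-o(n)$ edges.
\end{thm}
\begin{proof}
Let $v$ be a vertex of the tree whose parent edge has weight $w$. Provided that this edge lies in $G$, the part of $H$ below $v$ depends only on $w$ and on the weights and labels in the subtree of $v$. We define it by the same rule for every $w$, counting the parent edge towards $\deg_G(v)$. Every vertex has at least two children in it. The messages $I$ and $J$ from $v$ to its parent are then functions of $w$ and the subtree. Together with the indicator that $v$ prefers its parent edge, they define two profiles $\mathcal I_\varepsilon$ and $\mathcal J_\varepsilon$.

With probability $1-O(\varepsilon)$, uniformly in $w$, the vertex $v$ and all its children in $G$ have label $0$. In that case $v$ has the same children in $H$ as in $G$. By~\eqref{eq:IJ}, in the supremum norm,
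\[\mathcal I_\varepsilon=\mathcal T\mathcal J_\varepsilon+O(\varepsilon),\qquad\mathcal J_\varepsilon=\mathcal T\mathcal I_\varepsilon+O(\varepsilon).\]
For the same reason, $\Delta_\varepsilon$ is within $O(\varepsilon)$ of the value of $\Delta$ on the counts of these profiles. The functions in the image of $\mathcal T$ have derivatives bounded by $f$ in absolute value, so this image is precompact. The joint law of $(T,Z,Z^-)$ is continuous in total variation under uniform convergence of profiles, because $a\le\Phi$ and $\Phi$ is integrable.

Suppose that $\Delta_\varepsilon>0$ along a sequence $\varepsilon\to0$. A subsequential limit of the two profiles satisfies the hypotheses of Lemma~\ref{lem:fixed}. So, after exchanging the names $I$ and $J$ if necessary, both $\beta=\sup_w\PP(I=0)$ and $\beta'=\sup_w\PP(J=1)$ tend to zero along the subsequence. By~\eqref{eq:IJ}, the event $I=0$ requires two children with $J=1$, and $J=1$ requires a child with $I=0$. The probability that some child edge in $G$ is heavier than $L$ is at most $\Phi(L)+\lambda(L)\le Ce^{-L/2}$. Hence, for every $L$,
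\[\beta\le(\beta'L)^2+Ce^{-L/2},\qquad\beta'\le\beta L+Ce^{-L/2}.\]
When $\beta$ and $\beta'$ are small, suitable choices of $L$ give $\beta\le2(\beta')^{7/4}$ and $\beta'\le2\beta^{3/4}$, which force $\beta=\beta'=0$. But then one of $X_o,Y_o$ is almost surely $0$ and the other is at least $3$, so $\Delta_\varepsilon=0$. This contradiction shows that Lemma~\ref{lem:cavity} applies for all small $\varepsilon$.
\end{proof}

We fix such an $\varepsilon$ for the rest of the paper.

\section{$2$-Factors of $\CF(n,3)$ with Few Cycles}\label{sec:few}

Call a matching $P$ \emph{scattered} in a graph if it covers less than a third of the vertices of every connected subgraph that contains a cycle. Given a $2$-matching $F$, place $2-\deg_F(v)$ \emph{tokens} on each vertex $v$. There are at least two tokens unless $F$ is a $2$-factor.

\begin{lem}\label{lem:token}
Let $\Gamma$ be a graph on $[n]$ of minimum degree at least three that satisfies (P2), and let $P$ be a scattered matching in $\Gamma$. Let $F$ be a largest $2$-matching of $\Gamma$ containing $P$, and fix one of its tokens. Then there are at least $\delta n/3$ vertices $x$ for which some $2$-matching containing $P$ has this token moved to $x$ and all other tokens in place.
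\end{lem}
\begin{proof}
Suppose that the token is at $x$, and take any edge $xy$ outside the current $2$-matching. By maximality $y$ has degree two in the $2$-matching, and at least one of its two edges $yz$ is not in $P$. Replacing $yz$ by $xy$ moves the token to $z$. Consider all sequences of such moves starting from $F$. Let $S$ be the set of positions of the token, $Y$ the set of vertices that play the role of $y$, and $R$ the connected graph of all edges added or removed.

Every vertex of $R$ has degree at least two in $R$, and a vertex of $Y\setminus V(P)$ has degree at least three. Put $j=e(R)-v(R)=\frac12\sum(\deg_R-2)$, so that $|Y\setminus V(P)|\le2j$. Every edge of $R$ meets $Y$, and therefore
\[v(R)\le e(R)\le2|Y|+2j\le2|Y\cap V(P)|+6j.\]
If $v(R)\le\delta n$, then (P2) gives $|Y\cap V(P)|\ge0.47\,v(R)$, although $P$ is scattered. So $v(R)>\delta n$. If $|S|<\delta n/3$, choose $2|S|$ vertices of $Y\setminus S$. Each has two neighbors in $S$. This gives a subgraph with $3|S|$ vertices and at least $4|S|$ edges, contrary to (P2).
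\end{proof}

\begin{lem}\label{lem:extend}
W.h.p.\ every scattered matching of $G_1$ with at most $n/\log n$ edges is contained in a $2$-factor of $G_1$.
\end{lem}
\begin{proof}
Condition on $(H,A,W_1,W_2)$. We may assume that $|A|\ge(1-\delta/10)n$, that $W_1$ contains $\Omega(n)$ disjoint stars, and that $H$ has a $2$-matching with at least $(1-\gamma)n$ edges, where $1/\log n\le\gamma=o(1)$. For a matching $P\subseteq H_Z$, let $m(Z,P)$ be the largest size of a $2$-matching of $H_Z$ containing $P$. We claim that w.h.p.\ the following holds for all $Z\subseteq W_1$ with $|Z|\le5\gamma n$ and all matchings $P\subseteq H_Z$ with $|P|\le\gamma n$:
\begin{quote}
If $G_1$ satisfies (P2), $P$ is scattered in $G_1$ and $m(Z,P)<n$, then $m(Z,P)$ can be increased by adding at most two vertices of $W_1$ to $Z$.
\end{quote}
There are $e^{o(n)}$ choices of $Z$, and after revealing the heads of $Z$ there are $e^{o(n)}$ choices of $P$. So it suffices to bound the conditional probability of failure for one choice by $e^{-\Omega(n)}$. If a revealed subgraph of $G_1$ violates (P2), or $P$ is not scattered in it, there is nothing to prove. Hence we may apply Lemma~\ref{lem:token} to the graphs below.

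Take an optimal $2$-matching of $H_Z$. One of its tokens can be moved to any vertex of a set $S\subseteq A$ with $|S|\ge\delta n/5$. Reveal the heads of the centers of the stars that avoid $Z$. By Lemma~\ref{lem:heads}, with probability $1-e^{-\Omega(n)}$ there are $\Omega(n)$ centers $u$ with $h(u)\in S$.

For each such $u$ separately, move the token to $h(u)$ and add the edge $uh(u)$. If $u$ carried a token, we are done. Otherwise remove an edge $uz\notin P$ of the $2$-matching, where $z$ is a leaf of the star. We now have a $2$-matching of $H_{Z\cup\{u\}}$ of the original size with a token at $z$. If it is not optimal, we are again done. If it is, a second token can be moved to any vertex of a set $S_z\subseteq A$ with $|S_z|\ge\delta n/5$. The events $h(z)\in S_z$ are independent for different stars, and each has probability at least $\delta/6$. If one of them occurs, we can add $zh(z)$. This proves the claim.

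Given $P$, start with the smallest $Z$ such that $P\subseteq H_Z$, so $|Z|\le\gamma n$. Inserting an edge of $P$ into a $2$-matching requires the removal of at most two edges outside $P$, so $m(Z,P)\ge(1-2\gamma)n$. At most $2\gamma n$ applications of the claim give a $2$-factor.
\end{proof}

Next we choose $P$ at random among edges that can be switched. Divide $(0,\Lambda]$ into $O(\log^6n)$ \emph{windows}, which are half-open intervals of length $1/\lceil\log^5n\rceil$. No window straddles $K$. An edge $e$ of $G_1$ is \emph{tame} if $\xi(e)\le\Lambda$ and each end $v$ of $e$ satisfies one of the following:
\begin{itemize}
\item no other edge of $K_n$ at $v$ has its weight in the window of $\xi(e)$;
\item $v\in A$ and $\xi(e)>K$.
\end{itemize}

\begin{lem}\label{lem:tame}
W.h.p.\ every cycle of $G_1$ has a tame edge.
\end{lem}
\begin{proof}
Condition on $G^\Lambda$, with maximum degree at most $10\log n$. The windows of its edges are independent and uniform. For a cycle of length $l$ in $G^\Lambda$, reveal first the windows of all other edges, and then those of the cycle in order. Suppose that every edge of the cycle shares its window with an adjacent edge. Each edge of the cycle then either repeats the window of an earlier adjacent edge, or is next to an edge of the cycle that does. So there are at least $l/3$ repeats, which has probability at most $2^l(10/\log^5n)^{l/3}$. The expected number of $l$-cycles in $G^\Lambda$ is at most $\Lambda^l$, and the sum over $l$ of the products is $o(1)$.
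\end{proof}

Let $p=1/\log^2n$. Choose a matching $P$ of tame edges with probability $p^{|P|}/\Xi$, where $\Xi$ is the normalizing constant, and call its edges \emph{pins}. Let $N(P)$ be the number of $2$-factors of $G_1$ that contain $P$. If $N(P)>0$, let $F$ be one of them, chosen uniformly. Given the weights and labels, a pair $(P,F)$ has probability
\begin{equation}\label{eq:weight}
\frac{p^{|P|}}{\Xi\,N(P)}.
\end{equation}

\begin{lem}\label{lem:pins}
W.h.p.\ $N(P)>0$. Given $(H,A,W_1,W_2,G_1,F)$, the heads of $W_2$ are still independent and uniform as in Lemma~\ref{lem:heads}.
\end{lem}
\begin{proof}
Any $j$ given edges are all pins with probability at most $p^j$. So $\EE|P|\le3np$, and w.h.p.\ $|P|\le n/\log n$. Under (P1), any $j$ given vertices are all covered with probability at most $(10p\log n)^{j/2}$, as one sees by repeatedly choosing the pin at the first vertex not yet covered. By Lemma~\ref{lem:subgraph}, the expected number of connected unicyclic subgraphs of $G$ with $v$ vertices and maximum degree at most $10\log n$ is at most $(eC_0)^v$. Hence $P$ fails to be scattered with probability at most
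\[o(1)+\sum_{v\ge3}(2eC_0)^v(10/\log n)^{v/6}=o(1),\]
and Lemma~\ref{lem:extend} applies.

For the second statement, the permutations used in Lemma~\ref{lem:heads} for $w\in W_2$ preserve $G_1$ and its weights. They preserve the set of weights at each vertex outside $A$, and at vertices of $A$ they move only weights above $K$. So they preserve the tame edges, and with them the law of $(P,F)$.
\end{proof}

\begin{thm}\label{thm:few}
W.h.p.\ $F$ has at most $\log^{10}n$ cycles.
\end{thm}
\begin{proof}
All expectations in this proof are restricted to the event that (P1) holds and $N(P)>0$.

\emph{Cycles with a pin.} The \emph{state} of an end of a pin records whether that end prefers the pin and whether it lies in $A$. The \emph{type} of a pin consists of its window and the unordered pair of states of its ends. There are $O(\log^6n)$ types.

Let $uv$ and $u'v'$ be pins of one type, named so that $u,u'$ have the same state and $v,v'$ have the same state. Suppose that no edge of $G^\Lambda$ joins them. To \emph{switch} them, exchange the weights of $uv$ and $uv'$, exchange the weights of $u'v'$ and $u'v$, and replace $uv,u'v'$ by $uv',u'v$ in $P$ and in $F$. For a fixed quadruple of vertices, this exchange preserves the law of the weights.

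At each of the four vertices, either the new pin has the same rank as the old one, or the vertex lies in $A$ and both weights exceed $K$. So all states are preserved, and the only change in $G$ is the replacement of the two edges. The set $A$, the degrees, and whether the third edge of a vertex leads to $A$ are all unchanged. Hence $W_1$ and $W_2$ are unchanged, and the new pins lie in $G_1$. They are tame and of the same type. Property (P1), and the tameness and types of the other edges, are preserved. Since $G_1-P$ and $V(P)$ do not change, \emph{neither does $N(P)$}. Adding one tame edge multiplies $\Xi$ by a factor in $[1,1+p]$. Therefore a switch changes~\eqref{eq:weight} by a factor of at most $(1+p)^2\le2$.

Fix a type. Let $B$ be the number of pins of this type, and $Y_j$ the number of cycles of $F$ with exactly $j$ of them. Suppose that $B=b\ge80\log n$ and $1\le j\le b/2$. Each of the $j$ pins on such a cycle can be switched with at least $b-j-20\log n\ge b/4$ pins on other cycles, and the switch merges two cycles. Conversely, a configuration arises from at most $2b$ such switches. Indeed, given the oriented pin $v'u$, the pin $vu'$ is the $j$th pin of this type met on continuing along $F$ from $u$. Double counting gives
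\[\frac{jb}4\,\EE[Y_j;B=b]\le4b\,\PP(B=b).\]
At most one cycle has more than $b/2$ pins of this type, and the values $b<80\log n$ contribute at most $80\log n$ cycles. Summing over $j$ and $b$ gives $\EE\sum_{j\ge1}Y_j=O(\log n)$. So the expected number of cycles with a pin is $O(\log^7n)$.

\emph{Cycles without a pin.} Let $C$ be a cycle of $F$ that has a tame edge but no pin, and let $e$ be its first tame edge in some fixed order. Then $P+e$ is a matching contained in $F$, and $N(P+e)\le N(P)$. So the pair $(P+e,F)$ is at least $p$ times as likely as $(P,F)$. The map $(P,F,C)\mapsto(P+e,F,C)$ is injective, because $e$ is the only pin on $C$. Hence the expected number of such cycles is $O(p^{-1}\log^7n)=O(\log^9n)$. Lemma~\ref{lem:tame} and Markov's inequality complete the proof.
\end{proof}

\section{Hamiltonicity of $\CF(n,k)$ Graphs for $k\ge3$}\label{sec:ham}

Condition on $(H,A,W_1,W_2,G_1,F)$. We may assume that $F$ has at most $m=\lfloor\log^{10}n\rfloor$ cycles and that (P3)--(P5) hold for $G_1$, since they pass to spanning subgraphs. All distances are now taken in $G_1$, and $B(u)$ is the ball of radius $\rho$ about $u$. We may also fix $\Omega(n)$ disjoint stars in $W_2$ with regular centers. Split these centers into sets $U_0,U_1,U_2,U_3$, each of size $\Omega(n)$. The only randomness we use lies in the heads of the centers and of the leaves.

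We work with Hamilton paths and cycles of $K_n$ in which some edges are declared \emph{fake} and all others belong to $G$. A Hamilton path $v_1\dots v_n$ has a \emph{fixed end} $v_1$ and an \emph{active end} $v_n$. For $i\le n-2$, the \emph{rotation} with pivot $v_i$ adds the edge $v_nv_i$, removes $v_iv_{i+1}$, and makes $v_{i+1}$ the active end. A \emph{walk} consists of $\lfloor\rho/3\rfloor$ successive rotations, each of which adds an edge of $G_1$ that is not on the path and is not the edge just removed. Such an edge always exists, because $G_1$ has minimum degree three.

\begin{lem}\label{lem:walk}
If a walk removes only edges of $G_1$, then at least $\rho/50$ distinct vertices of $A$ occur as active ends.
\end{lem}
\begin{proof}
The edges added and removed trace a non-backtracking route in $G_1$ with $2\lfloor\rho/3\rfloor$ steps, on which every second vertex is an active end. By (P3) these edges contain at most one cycle $C$. The route is therefore a path, or it consists of a path, a run around $C$ in one direction, and another path.

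Suppose that the run includes $2|C|$ steps starting from an active end. If $|C|$ is even, its first edge is added twice without being removed in between, which is impossible. If $|C|$ is odd, every vertex of $C$ occurs as the active end. But all the pivots lie on $C$, so the vertex of $C$ nearest to the fixed end never changes position, which is again a contradiction.

So the run has at most $2|C|$ steps, and it contains a path at least a third as long as itself. Hence the route contains a path at least a fifth as long as itself, and (P5) applies.
\end{proof}

We will maintain a set $X$ of vertices near which we have worked. An element of $X$ is \emph{isolated} if it is at distance more than $2\rho$ from all other elements. To \emph{query} a vertex $a\in A$ against a set $U$ of centers, go through the centers $u\in U$ at distance more than $2\rho$ from $X$ and ask whether $h(u)=a$. At the first positive answer the query \emph{succeeds}: we stop and add $u$ to $X$. Put $q=\exp(-\sqrt{\log n})$.

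\begin{lem}\label{lem:query}
Suppose that $|U|\ge n/\log^{1/4}n$, that $|X|\le n^{0.8}$, and that $X$ contains all centers of $U$ that have answered positively. Take at least $\rho/50$ vertices of $A$ not yet queried against $U$, and query them in turn until two queries succeed. Conditionally on all earlier answers, two successes occur with probability at least $1-q$.
\end{lem}
\begin{proof}
The centers within distance $2\rho$ of a given vertex lie within $4\rho$ of any one of them, so by regularity there are at most $n^{0.1}$. Hence at least $|U|/2$ centers are available to each query. Given the earlier answers, their heads are independent and uniform on subsets of $A$ that contain the queried vertex. So each query succeeds with conditional probability at least $1-(1-1/n)^{|U|/2}\ge|U|/(4n)$. Fewer than two succeed with probability $\exp(-\Omega(\log^{3/4}n))\le q$.
\end{proof}

A vertex of a Hamilton path or cycle is \emph{special} if it is an end of the path, or lies on an edge of it that is fake or outside $G_1$. The set $X$ \emph{covers} the path or cycle if all special vertices are within distance $\rho$ of $X$. A center $u$ is \emph{clean} if $B(u)$ contains no special vertex. A \emph{port} of a vertex $a$ is a clean center $u$ with $h(u)=a$.

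\begin{lem}\label{lem:growth}
Let $U\in\{U_1,U_2,U_3\}$, $|X|\le n^{0.7}$ and $1\le s<M\le n^{0.6}$. Suppose we are given $s$ Hamilton paths covered by $X$, each with a port of its active end, and that these $s$ ports are distinct isolated elements of $X$. Suppose that all earlier queries against $U$ were made within distance $\rho$ of the other elements of $X$, and that the centers they found lie in $X$.

Then, with probability at least $1-q^{s/5}$, queries against $U$ that add at most $6M$ elements to $X$ produce $M$ Hamilton paths covered by $X$. Their active ends are distinct vertices of $A$ and have ports that are isolated in $X$. Each of these paths arises from a given path by $O(\log^2n)$ rotations that remove no fake edge. A center in the original $X$ that is clean for that given path, and is not one of the $s$ ports, stays clean.
\end{lem}
\begin{proof}
Take a path whose active end has the port $u$. Rotate with pivot $u$, using the edge $uh(u)$, and continue with a walk. Since $u$ is clean and $B(u)$ induces a tree, the walk moves away from $u$ inside $B(u)$ and removes only edges of $G_1$ that are not fake. By Lemma~\ref{lem:walk} it meets at least $\rho/50$ active ends in $A$, and none of them has been queried against $U$. By Lemma~\ref{lem:query}, with conditional probability at least $1-q$ we find centers for two of these ends. The new centers are isolated in $X$, and the other elements of $X$ cover the two paths, so the new centers are ports. Call the two paths the children of the path we took.

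Proceed generation by generation. In a generation of size $j$, more than $j/4$ paths fail with probability at most $(2q^{1/4})^j$. Otherwise the next generation has size between $3j/2$ and $2j$. So, except with probability $\sum_{j\ge s}(2q^{1/4})^j\le q^{s/5}$, we reach size at least $M$ within $O(\log n)$ generations. A path with only one successful query may keep its single child, so the number of centers found is the total size of the new generations, which is at most $6M$. The balls about the ports used are disjoint, so the active ends in a generation are distinct. All new special vertices lie in these balls, which gives the last statement.
\end{proof}

A \emph{slot} is a fake edge together with one of its ends.

\begin{lem}\label{lem:start}
Using only queries against subsets of $U_0$, w.h.p.\ we can find a Hamilton cycle with at most $m$ fake edges and a set $X$ of at most $4m$ vertices that covers it, such that every slot has its own port, which is isolated in $X$.
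\end{lem}
\begin{proof}
Given any family of cycles of $F$, take a maximal set $O$ of vertices on them that has pairwise distances above $3\rho$ and at most one vertex on each cycle. Let $t=|O|$, and let $j$ cycles of the family miss $O$. All vertices of these $j$ cycles are within distance $3\rho$ of $O$. Take a breadth-first forest rooted at $O$. On each of the $j$ cycles choose an edge outside the forest, and join both its ends to $O$ through the forest. The resulting graph has at most $t+6\rho j$ vertices, and its number of edges exceeds its number of vertices by $j-t$. By (P3) and $c\le1/(12C_1)$ we get $j-t\le(t+j)/2$. So $O$ meets at least a quarter of the cycles in the family.

By repeating this, we choose one vertex on every cycle of $F$, in $O(\log\log n)$ classes. Remove one edge of $F$ at each chosen vertex, and link the resulting paths into a Hamilton cycle by fake edges. The slots can then be colored with $O(\log\log n)$ colors so that slots of one color are more than $2\rho$ apart. Give each color an equal share of $U_0$, and let $X$ be the set of ends of the fake edges.

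Treat the slots in turn. For a slot at $x$, delete its fake edge $xy$ and perform a walk from the active end $x$. If the walk removes another fake edge, stop there and join the new active end to $y$ by a fake edge. Two slots have then disappeared, including the one at $x$, and the other slots keep their vertices and ports. Otherwise, query the active ends of the walk that lie in $A$ against the share of the color of the slot, until one query succeeds. These ends lie in $B(x)$, so they have not been queried against this share. By Lemmas~\ref{lem:walk} and~\ref{lem:query}, we succeed at some end $a$ with probability at least $1-q$. Take the path with active end $a$ and close it by the fake edge $ay$. The slot has moved to $a$, and the center found is assigned to it.

The total probability of failure is at most $2mq=o(1)$. All special vertices stay within distance $\rho$ of the initial set $X$, so the centers found remain clean.
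\end{proof}

\begin{thm}\label{thm:ham}
W.h.p.\ $\CF(n,3)$, and hence $\CF(n,k)$ for every $k\ge3$, has a Hamilton cycle.
\end{thm}
\begin{proof}
Start from Lemma~\ref{lem:start}. We remove the fake edges in at most $m$ rounds, making all choices by fixed rules. Put $s=\lceil\log^{14}n\rceil$, $M=\lfloor n^{0.6}\rfloor$ and $M'=\lfloor M/s\rfloor$. A round deletes one fake edge, which leaves a Hamilton path with ports at its left and right ends. It then takes four steps.
\begin{enumerate}
\item Apply Lemma~\ref{lem:growth} with $U_1$ at the right end, to obtain $s$ paths with distinct right ports.
\item For each of these $s$ paths, apply Lemma~\ref{lem:growth} with $U_2$ at the left end, to obtain a group of $M$ paths with distinct left ports. These $s$ runs are separate: each starts from the same $X$ and ignores the answers received by the others. Afterwards add all centers found to $X$. Select $M'$ paths from each group, greedily, so that all $sM'$ left ports are distinct.
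\item For each $i\le M'$, take the $i$th selected path of every group. These $s$ paths have distinct isolated right ports. Apply Lemma~\ref{lem:growth} to them with $U_3$, to obtain $M$ paths with distinct right ends in $A$. These runs are again separate, and they also ignore the answers from $U_3$ in earlier rounds.
\item The left ports are still clean. In each of the $MM'$ paths, rotate at the left end with the left port as pivot. The new left end $z$ is a leaf of the star of that port. If $z$ is adjacent in $G$ to the right end $a$, close the path into a cycle.
\end{enumerate}
If some path closes, we keep that cycle and add to $X$ the centers of $U_3$ used to produce it. The cycle is covered by $X$ and has one fake edge fewer. The ports of the remaining slots are still clean and isolated, and no query has been made in their balls. Throughout, $|X|=O(msM)\le n^{0.7}$.

To bound the probability of failure in Steps 1 and 2, condition on all heads except those of $U_1\cup U_2$. The procedure sees these remaining heads only through queries. Lemma~\ref{lem:growth} therefore applies to each run, conditionally on the answers received before the step in question. Over all rounds, the probability of failure is at most $m(s+1)q^{1/5}=o(1)$.

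For Steps 3 and 4, condition instead on the heads of $U_0\cup U_1\cup U_2$. The input to Step 3 in any round is then determined by the sequences of rotations that produced the cycles kept in earlier rounds. Each sequence has length $O(\log^2n)$, so there are at most $\exp(O(m\log^3n))$ possible inputs. Fix one of them, without conditioning on its occurrence. By Lemma~\ref{lem:growth}, Step 3 fails on this input with probability at most $Mq^{s/5}$.

If it succeeds, the $MM'$ pairs $(z,a)$ in Step 4 are distinct. Indeed, pairs with the same index $i$ have different right ends, and pairs with different indices use different stars. If one of the pairs is an edge of $H$, we are done. Otherwise, since the heads of the leaves are independent of each other and of those of the centers, the probability that no pair has $h(z)=a$ is at most $\exp(-MM'/n)\le\exp(-n^{0.1})$. The probability that Step 3 or Step 4 fails on some possible input is thus at most
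\[\exp\big(O(\log^{13}n)\big)\Big(Mq^{s/5}+e^{-n^{0.1}}\Big)=o(1).\]
Hence w.h.p.\ all rounds succeed, and the last cycle is a Hamilton cycle of $G$.
\end{proof}

\end{document}
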